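# Irregular KZ connections and a wild Drinfeld–Kohno theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Knizhnik–Zamolodchikov (KZ) connection of a simple Lie algebra, with a pole of arbitrary order, to a flat connection in all irregular times which preserves the quantum Stokes matrices. We prove that the quantum Stokes multipliers satisfy the relations of a periodic bosonic extension of $U_q(\mathfrak n)$, and that the monodromy in the irregular times is given by the braid symmetries of this algebra.

*Keywords:* irregular KZ equations, isomonodromy deformation, Stokes matrices, bosonic extensions, braid groups.

## 1 Introduction

The Drinfeld–Kohno theorem [Dr, Ko] computes the monodromy of the KZ connection by the R-matrix of a quantum group. Since the KZ connection quantizes the Schlesinger equations [Res], the theorem is the quantum counterpart of the braid group action on monodromy data of Fuchsian systems. A pole of order two brings a new deformation parameter, a regular element of a Cartan subalgebra. The quantum connection in that direction is the dynamical, or Casimir, connection [FMTV, MTL]. Boalch [Bo1] identified its classical limit with an isomonodromy system, and Toledano Laredo [TL] proved that its monodromy is the quantum Weyl group action.

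The classical theory exists for poles of any order $k+1$. The deformation equations are those of Jimbo, Miwa and Ueno [JMU], and their monodromy is the action of a wild mapping class group on Stokes data [Bo2]. Less is known on the quantum side. Connections in the irregular times were constructed for $\mathfrak{sl}_2$ in [JNS], and for poles of order three in type A in [NS, Rem]. For general Lie algebras, singular modules and connections in some of the times appear in [FFT, FR, GMR]. Xu [X2] has recently studied quantum Stokes matrices of $\mathfrak{gl}_n$ at higher order poles, for a normal form model of the irregular KZ equation; see also [X3]. He asks for the corresponding quantum isomonodromy system, and for the law by which the Stokes matrices vary. This leads to the Drinfeld–Kohno problem for a pole of arbitrary order: construct the quantum connection in all irregular times, and compute its monodromy.

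We solve this problem for every simple Lie algebra $\mathfrak g$ and every $k$, for one irregular pole on $\mathbb P^1$ with regular leading term and any number of simple poles. The connection is constructed in Theorem 3.3, and it preserves the quantum Stokes matrices by Theorem 3.7. The simple root entries of these matrices satisfy the relations of an algebra $\mathcal A_k$ (Theorem 4.4). This algebra is a $2k$-periodic version of the bosonic extension, which first arose as a quantum Grothendieck ring [HL]. The monodromy acts on it by the braid symmetries of Kashiwara, Kim, Oh and Park [KKOP] (Theorem 5.2). For irrational coupling constant this determines the monodromy representation (Theorem 5.4). To our knowledge, no such monodromy theorem was known for $k\ge2$. We claim no novelty for $k=1$, and include that case because the proofs use it.

The main idea comes from Xu's paper [X1], which treats $k=1$ and $\mathfrak{gl}_n$. There the KZ equation in one auxiliary variable is regarded as a linear system with quantized coefficients, whose Stokes matrices are constant along the Casimir transport, and the classical limit is controlled by comparing filtration degrees with powers of $\hbar$. We use a degree count of this kind to build the connection. We then use the constancy of Stokes matrices twice: moving a simple pole to infinity gives the relations of $\mathcal A_k$, and moving the leading term around a root hyperplane gives the monodromy. Several irregular poles, ramified types and non-regular leading terms are not treated. We also do not compare our equation with the model of [X2], whose coefficient algebra is different.

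Section 2 recalls the classical Hamiltonians and defines $\mathcal A_k$. Section 3 constructs the connection and its quantum Stokes matrices. Section 4 derives their relations, and Section 5 computes the monodromy.

## 2 Preliminaries on irregular types and bosonic extensions

### 2.1 Notation

Let $\mathfrak g$ be a complex simple Lie algebra, with Cartan subalgebra $\mathfrak h$, Weyl group $W$, simple roots $\alpha_i$, fundamental weights $\omega_i$ and Chevalley generators $e_i,f_i$. We identify $\mathfrak h$ with $\mathfrak h^*$ by the invariant form for which short roots have square length 2. Put $d_i=(\alpha_i,\alpha_i)/2$ and $a_{ij}=(\alpha_i,\alpha_j)/d_i$. The number $h^\vee$ is defined by $\sum_{\alpha>0}\alpha(x)\alpha(y)=h^\vee(x,y)$. The real open dominant chamber is denoted by $\mathcal C$.

Choose root vectors with $(e_\alpha,e_{-\alpha})=1$, and put $C_\alpha=e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha$. Let $\Omega=\sum_b x^b\otimes x_b$ be the Casimir tensor and $\Omega_0$ its Cartan part. On the weight space $V[\mu]$ of a finite dimensional irreducible module $V$, the operator $\sum_{\alpha>0}C_\alpha$ is the scalar $c_V-(\mu,\mu)$, where $c_V$ is the Casimir eigenvalue. For $\hbar\in\mathbb C^*$, the Casimir connection on $V$ over $\mathfrak h_{\rm reg}$ is
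$$\nabla^V=d-\frac\hbar2\sum_{\alpha>0}\frac{d\alpha}{\alpha}C_\alpha .$$
We write $q^t=e^{\pi\mathrm i\hbar t}$, $q_i=q^{d_i}$ and $\epsilon_l=(-1)^l$. The symmetric $q_i$-binomial coefficient is $\binom np_i$.

### 2.2 Irregular types and isomonodromy Hamiltonians

Fix $k\ge1$. The space of irregular types is
$$\mathbb B=\Big\{Q=\sum_{j=1}^ku_j\frac{z^j}{j}\ \Big|\ u_j\in\mathfrak h,\ u:=u_k\in\mathfrak h_{\rm reg}\Big\}.$$
We put $R=\mathbb C[\mathbb B]$, and $u_j=0$ for $j>k$. Since $\mathbb B$ retracts onto $\mathfrak h_{\rm reg}$, the group $\pi_1(\mathbb B/W)$ is the braid group $Br_W$. Throughout, $\xi=xz^j$ with $x\in\mathfrak h$ and $1\le j\le k$, and $\partial_\xi$ is the constant vector field with $\partial_\xi Q=\xi$.

Let $L=uz^{k-1}+\cdots\in\mathfrak g((z^{-1}))$. There is a unique $g=\exp(\sum_{d\ge1}\eta_dz^{-d})$ with $\eta_d\in\mathfrak h^\perp$ such that $D=\mathrm{Ad}_g^{-1}L$ is $\mathfrak h$-valued. The coefficients of $g$ and $D$ are polynomials over $\mathbb C[\mathfrak h_{\rm reg}]$ in the lower coefficients of $L$. The series $D$ is invariant under conjugation of $L$ by $\exp\mathfrak g_+$, where $\mathfrak g_+=z^{-1}\mathfrak g[[z^{-1}]]$. Put
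$$I_\xi=-\mathrm{Res}\,(\xi,D),$$
where Res is the coefficient of $z^{-1}$. If $L=L_0+\sum_\alpha L_\alpha e_\alpha$ with $L_0$ valued in $\mathfrak h$, then perturbation theory gives
$$dI_\xi=-\mathrm{Res}\,(\mathrm{Ad}_g\xi,dL),\qquad D=L_0+\sum_{\alpha>0}\frac{L_\alpha L_{-\alpha}}{\alpha(L_0)}\,\alpha+\cdots,\tag{2.1}$$
where the omitted terms are at least cubic in the $L_\alpha$. The $I_\xi$ are the Hamiltonians of the equations of [JMU]; see [BHH]. The deformation matrix of those equations is the polynomial part $(\mathrm{Ad}_g\xi)_+$.

### 2.3 Periodic bosonic extensions

**Definition 2.1.** The algebra $\mathcal A_k$ is generated by commuting elements $K_i^{\pm1}$ and elements $B_{i,l}$, $l\in\mathbb Z$, subject to
$$K_iB_{j,l}K_i^{-1}=q^{\epsilon_l(\alpha_i,\alpha_j)}B_{j,l},\qquad B_{i,l+2k}=q_i^2B_{i,l}K_i^{2\epsilon_l},\tag{2.2}$$
$$\sum_{p=0}^{1-a_{ij}}(-1)^p\binom{1-a_{ij}}p_iB_{i,l}^pB_{j,l}B_{i,l}^{1-a_{ij}-p}=0\qquad(i\ne j),\tag{2.3}$$
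and, for $m=l+1$ and for $l+2\le m\le l+2k-2$,
$$B_{i,l}B_{j,m}=q^{-\epsilon_l\epsilon_m(\alpha_i,\alpha_j)}B_{j,m}B_{i,l}+\delta_{ij}\delta_{m,l+1}(1-q_i^2)\big(1-\delta_{k1}K_i^{-2\epsilon_l}\big).\tag{2.4}$$

For $\hbar\notin\mathbb Q$, let $T_i$ be the following substitution on words in the generators:
$$T_i(K_j)=K_jK_i^{-a_{ij}},\qquad T_i(B_{i,l})=B_{i,l+1},$$
$$T_i(B_{j,l})=\prod_{p=1}^n(q_i^p-q_i^{-p})^{-1}\sum_{p=0}^n(-1)^pq_i^{n/2-p}\binom np_iB_{i,l}^pB_{j,l}B_{i,l}^{n-p}\qquad(j\ne i,\ n=-a_{ij}).\tag{2.5}$$

By (2.2) and (2.4), generators with even $l$ can be moved to the right of those with odd $l$. So for $\hbar\notin\mathbb Q$ and a weight $\nu$, there is at most one irreducible module generated by a vector which is killed by all $B_{i,l}$ with $l$ even and on which $K_i=q^{(\alpha_i,\nu)}$. We denote it by $L_k(\nu)$.

**Remark 2.2.** The algebra $\mathcal A_1$ is $U_q(\mathfrak g)$ in rescaled generators. For $k=\infty$, relations (2.3) and (2.4) define the bosonic extension, and the $T_i$ are its braid symmetries, up to normalization [HL, KKOP]. Goncharov and Shen [GS] quantize spaces of Stokes data and their braid group actions by cluster methods. No result of these papers is used below.

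## 3 Irregular KZ connections and isomonodromy deformation

### 3.1 Irregular KZ equations

Let $\mathfrak b=\mathfrak h\oplus\mathfrak n$ be any Borel subalgebra containing $\mathfrak h$. In Sections 3.1–3.4, positive roots and $\rho$ refer to $\mathfrak b$. Put $x_m=xz^{-m}$, and let $\hat{\mathfrak g}$ be the affine algebra at the level $c$ given by
$$[x_m,y_n]=[x,y]_{m+n}+c\,m\,\delta_{m+n,0}(x,y),\qquad\hbar(c+h^\vee)=-1.\tag{3.1}$$
Capital letters denote rescaled generators: $X_m=\hbar x_m$ and $E_{\alpha,m}=\hbar(e_\alpha)_m$.

The subalgebra $\mathfrak a=z^{-1}\mathfrak b[[z^{-1}]]+z^{-k}\mathfrak g[[z^{-1}]]$ has the $R$-valued character $\chi(X_m)=-(u_m,x)$. Let
$$\mathcal F=\mathrm{Ind}_{\mathfrak a}^{\mathfrak g_+}R_\chi,\qquad\mathbb M=\mathrm{Ind}_{\mathfrak g_+}^{\hat{\mathfrak g}}\mathcal F=U(\mathfrak g[z])\otimes\mathcal F,$$
with generating vector $\mathbf 1$. On $\mathcal F$ we have $X_k=-(u,x)$, and $X_m=0$ for $m>k$. An $R$-basis of $\mathcal F$ is given by ordered monomials in the $E_{-\alpha,m}$ with $\alpha>0$ and $1\le m<k$. Hence its weight spaces have finite rank.

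Place finite dimensional $\mathfrak g$-modules $V_1,\dots,V_N$ at distinct points $z_1,\dots,z_N$. The coinvariants of $V_1\otimes\dots\otimes V_N\otimes\mathbb M$ under the diagonal action $\Delta$ of $\mathfrak g[z]$ form the space
$$\mathcal M^{\mathfrak b}=V_1\otimes\dots\otimes V_N\otimes\mathcal F.$$
The *irregular KZ operators* are the commuting operators
$$\nabla_a=\partial_{z_a}-\mathcal L^{(a)}(z_a)-\hbar\sum_{a'\ne a}\frac{\Omega^{(aa')}}{z_a-z_{a'}},\qquad\mathcal L(z)=-\sum_{m\ge1}\sum_bz^{m-1}x^b\otimes X_{b,m}.\tag{3.2}$$
They are defined before taking coinvariants, and descend by the standard identity
$$[\nabla_a,\Delta(yp)]=\big(1+\hbar(c+h^\vee)\big)p'(z_a)y^{(a)}-\hbar\sum_b\Delta\Big([y,x_b]\frac{p(z)-p(z_a)}{z-z_a}\Big)x^{b\,(a)},$$
valid for $y\in\mathfrak g$ and $p\in\mathbb C[z]$; compare [FFT, FR].

### 3.2 Degrees and classical limit

For the moment, regard $\hbar$ as an indeterminate unrelated to $c$, and use the $X_m$ as generators. Put
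$$\deg X_m=\deg u_m=k-m,\qquad\deg\hbar=k,\qquad\deg z=1.$$
All relations are homogeneous. Let $\mathcal P$ be the $R[\hbar]$-algebra generated by the $X_m$, $m\ge1$, with $X_k=-(u,x)$ and $X_m=0$ for $m>k$. Let $\mathcal N$ be the $\hat{\mathfrak g}$-module induced from $\mathcal P$. It is also a right $\mathcal P$-module, and $\mathbb M=\mathcal N\otimes_{\mathcal P}\mathcal F$. By the PBW theorem these modules are free over $R[\hbar]$ and live in non-negative degrees. Therefore:

$(*)$ *An element of degree less than $pk$ which is divisible by $\hbar^p$ is zero.*

The quotient $\mathcal N/\hbar\mathcal N$ is the ring of polynomial functions, over $R$, of
$$L=uz^{k-1}-\sum_{m<k}\sum_bz^{m-1}x^bX_{b,m}.$$
For $m\ge1$, the operator $\hbar^{-1}[Y_m,\cdot\,]$ reduces to infinitesimal conjugation of $L$. The quotient $\mathbb M/\hbar\mathbb M$ is the ring of functions on
$$\mathcal X=Q'+z^{k-2}\mathfrak n[[z^{-1}]]+z^{-1}\mathfrak g[[z^{-1}]].$$
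We lift a polynomial to $\mathcal N$ by *ordering* its factors as follows: $\mathfrak n[z]$, then $\mathfrak h[z]$, then $\mathfrak n_-[z]$, then the positive modes of $\mathfrak n_-$, then the positive modes of $\mathfrak b$.

Let $\mathcal I_\xi\in\mathcal N$ be the ordered lift of $I_\xi$. It has weight zero and degree $k+j$. The vector $\mathcal I_\xi\mathbf 1$ is the ordered lift of $I_\xi|_{\mathcal X}$. A monomial of weight zero in it either begins with an element of $\mathfrak n[z]$ or contains only Cartan elements. Hence
$$\mathcal I_\xi\mathbf 1\in X_{-j}\mathbf 1+\mathfrak n[z]\mathbb M.\tag{3.3}$$

**Lemma 3.1.** *For $m\ge1$ we have $[Y_m,\mathcal I_\xi]\in\mathcal P$. For $y_m\in\mathfrak a$,*
$$(Y_m-\chi(Y_m))\,\mathcal I_\xi\mathbf 1=\hbar^2(c+h^\vee)\,j\,\delta_{jm}(x,y)\,\mathbf 1.$$

*Proof.* Since $I_\xi$ is invariant, $[Y_m,\mathcal I_\xi]=\hbar^2P$ with $\deg P=j-m<k$. Generators from $\mathfrak g[z]$ have degree at least $k$, so $P\in\mathcal P$. The left side of the identity is $\hbar^2P\mathbf 1$, an element of $\mathcal F$ with the same weight as $y$. It vanishes for $y\in\mathfrak n$, since $\mathcal F$ has no such weight. It vanishes for $y\in\mathfrak n_-$, since then $m\ge k$ and $\deg P\le0$.

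For $y\in\mathfrak h$ it is a multiple of $\mathbf 1$. We compute the coefficient of $\mathbf 1$ in the PBW basis, working modulo $\mathfrak n[z]\mathbb M$. The term $X_{-j}\mathbf 1$ contributes $\hbar^2cj\delta_{jm}(x,y)$. Any other term has the form $E_{\alpha,n}P'\mathbf 1$ with $\alpha>0$ and $n\le0$. It contributes $\hbar\alpha(y)E_{\alpha,n+m}P'\mathbf 1$, which survives only if $n+m\ge1$. In that case $E_{\alpha,n+m}P'\mathbf 1$ is divisible by $\hbar$ and has degree less than $2k$. By $(*)$ it is given by a single commutator, so it has a component along $\mathbf 1$ only if $P'$ is linear.

By (2.1), the relevant quadratic part of $I_\xi|_{\mathcal X}$ is
$$-\sum_{\alpha>0}\alpha(x)\,\mathrm{Res}\,\frac{z^j}{\alpha(Q')}\sum_{n\le0,\ n'<k}z^{n+n'-2}E_{\alpha,n}E_{-\alpha,n'}.\tag{3.4}$$
For each of the $m$ values $1-m\le n\le0$, the sum over $n'$ produces
$$-\hbar^2\alpha(y)\sum_{r=1}^kz^{r-m-2}\alpha(u_r)=-\hbar^2\alpha(y)z^{-m-1}\alpha(Q').$$
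The total contribution of (3.4) is $\hbar^2m\sum_{\alpha>0}\alpha(x)\alpha(y)\,\mathrm{Res}\,z^{j-m-1}=\hbar^2h^\vee j\delta_{jm}(x,y)$. ∎

We now return to a numerical $\hbar$ satisfying (3.1). The grading becomes a filtration of $\mathbb M$, whose associated graded module is the ring of functions on $\mathcal X$.

**Lemma 3.2.** *A vector $w\in\mathfrak n[z]\mathbb M$ on which $\mathfrak a$ acts by $\chi$ is zero.*

*Proof.* The symbol of $w$ is an $\mathfrak a$-invariant function on $\mathcal X$ which vanishes on $\mathfrak h$-valued series. Every $L\in\mathcal X$ can be made $\mathfrak h$-valued, order by order, by conjugating with $\exp(\mathfrak nz^{-d})$ for $d<k$ and with $\exp(\mathfrak gz^{-d})$ for $d\ge k$. These elements lie in $\exp\mathfrak a$. So the symbol is zero. ∎

### 3.3 Isomonodromy KZ connections

**Theorem 3.3.** *There is a unique connection on $\mathbb M$ over $\mathbb B$ which commutes with $\hat{\mathfrak g}$ and satisfies $\nabla_\xi\mathbf 1\in x_{-j}\mathbf 1+\mathfrak n[z]\mathbb M$. It is flat, and together with (3.2) it induces a flat connection on $\mathcal M^{\mathfrak b}$. There it has the form*
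$$\nabla_\xi=\nabla^{\mathcal F}_\xi-\sum_a\Xi_\xi^{(a)}(z_a)-\delta_{jk}\,\hbar\sum_{\alpha>0}\frac{\alpha(x)}{\alpha(u)}\,e_{-\alpha}e_\alpha.\tag{3.5}$$
*Here $\nabla^{\mathcal F}$ is the connection for $N=0$, and the last term acts diagonally on $V_1\otimes\dots\otimes V_N$. The element $\Xi_\xi(z)\in\mathfrak g\otimes\mathcal P[z]$ is the ordered lift of $(\mathrm{Ad}_g\xi)_+$ evaluated on polynomial $L$.*

*Proof.* By Lemma 3.1 and (3.1),
$$(Y_m-\chi(Y_m))\,\hbar^{-1}\mathcal I_\xi\mathbf 1=\partial_\xi\chi(Y_m)\,\mathbf 1\qquad(y_m\in\mathfrak a).$$
This is exactly the condition for
$$\nabla_\xi(a\mathbf 1)=(\partial_\xi a)\mathbf 1+\hbar^{-1}a\,\mathcal I_\xi\mathbf 1,\qquad a\in R\otimes U(\hat{\mathfrak g}),$$
to be well defined. The normalization is (3.3), and uniqueness follows from Lemma 3.2.

The connection preserves $\mathfrak n[z]\mathbb M$. Modulo this subspace, $\nabla_{\xi'}\nabla_\xi\mathbf 1$ equals $x_{-j}x'_{-j'}\mathbf 1$, which is symmetric in $\xi$ and $\xi'$. The curvature commutes with $R\otimes U(\hat{\mathfrak g})$, so Lemma 3.2 shows that it kills $\mathbf 1$. Hence it vanishes. Since $\nabla_\xi$ commutes with $\hat{\mathfrak g}$, it descends to coinvariants and commutes with (3.2).

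Both $\hbar\nabla_\xi$ and $\mathcal I_\xi$ give $R$-linear maps $\mathcal F\to\mathbb M/\mathcal F$. They commute with $\mathfrak g_+$, the second by Lemma 3.1, and they agree on $\mathbf 1$. So they coincide. In the coinvariants, a generator $x_{-n}$ on the left is replaced by $-\sum_az_a^nx^{(a)}$. By (2.1), the terms of $\mathcal I_\xi$ with one factor from $\mathfrak g[z]$ give the second term of (3.5). For degree reasons, terms with more such factors occur only for $j=k$. They are $-\sum_{\alpha>0}\frac{\alpha(x)}{\alpha(u)}E_{\alpha,0}E_{-\alpha,0}$, and give the last term. ∎

To obtain a $W$-equivariant object, we adjust the normalization and sum over Borel subalgebras.

**Definition 3.4.** Give $\mathbf 1$ the weight $-(k-1)\rho$, and let wt be the total weight operator on $\mathcal M^{\mathfrak b}$. The *isomonodromy KZ connection* on $\mathcal M^{\mathfrak b}$ is
$$\nabla-\frac\hbar2\sum_{\alpha>0}\frac{d\alpha(u)}{\alpha(u)}\,(\alpha,\mathrm{wt}).$$
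We put $\mathcal M=\bigoplus_{\mathfrak b\supset\mathfrak h}\mathcal M^{\mathfrak b}$, and denote the resulting connection by $\nabla^{\mathcal M}$.

The added form is closed and wt commutes with $\nabla$, so $\nabla^{\mathcal M}$ is flat. By the uniqueness in Theorem 3.3, it is equivariant under the Tits extension of $W$, which permutes the summands.

**Remark 3.5.** For $k=1$ this is the connection of [FMTV]. For $k=N=1$ and $z_1=0$, it is $\nabla^{V_1}$ on each summand. The idea of obtaining the Casimir connection from a family of induced $\hat{\mathfrak g}$-modules is due to Fedorov [Fe].

### 3.4 Normal form at infinity

Add an irreducible module $V$ at a variable point $z$, and write $\nabla$ for the isomonodromy KZ connection on $V\otimes\mathcal M$. We always work in a space of fixed total weight, which is finite dimensional. The polynomial $Q(z)$ acts on $V$. Put
$$\Lambda=\Omega_0+\frac{k-1}2\sum_{\alpha>0}C_\alpha\otimes1,\qquad\mathcal E(z)=e^{Q(z)}z^{\hbar\Lambda}.$$
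Both are scalar on each $V[\mu]\otimes\mathcal M[\nu]$.

**Proposition 3.6.** *There is a gauge transformation $G=1+O(z^{-1})$, holomorphic near $z=\infty$ and in all parameters, such that*
$$G^{-1}\nabla_zG=\partial_z-Q'(z)-\frac{\hbar\Lambda}z+O(z^{-2}),\qquad G^{-1}\nabla_tG=\nabla^V_t+\nabla_t^{\mathcal M}-\partial_tQ(z)+O(z^{-1})$$
*for every coordinate $t$ among the $u_j$ and the $z_a$.*

*Proof.* We work on one summand, with the normalizations of Theorem 3.3, and begin with $N=0$. Evaluate $\eta_d$ and $D=\sum_dD_dz^{k-1-d}$ on polynomial $L$, and lift them by ordering. Put $G_0=\exp(\sum_{d\le k}\eta_dz^{-d})$. The definition of $g$ and homogeneity give
$$G_0^{-1}\mathcal LG_0=\sum_{d=0}^kD_dz^{k-1-d}+\frac{\hbar\tau}z+O(z^{-2}),\qquad G_0^{-1}\Xi_\xi G_0=\xi+\delta_{jk}\hbar\tau_x+O(z^{-1}).$$
Here $\tau,\tau_x\in\mathrm{End}\,V$ have degree zero, so they depend only on $u$.

For $d<k$, invariance of $D$ and $(*)$ show that $D_d$ is central. For general $L$, the coefficient of $z^{-1}$ in $(x,D)$ is $(x,D_k)-X_0$. Its invariance and $(*)$ give $[(x,D_k),Y_m]=\hbar[X,Y]_m$. On $\mathbf 1$, each $D_d$ acts by its value at $L=Q'$. Hence the sum over $d$ acts on $V\otimes\mathcal F$ as $Q'+\hbar\Omega_0/z$.

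To find $\tau$ and $\tau_x$, put $u_1=\dots=u_{k-1}=0$. Let $\langle\,\cdot\,\rangle\in\mathrm{End}\,V$ denote the matrix element from $\mathbf 1$ to $\mathbf 1$. Since $\langle G_0\rangle$ commutes with $\mathfrak h$,
$$\langle(\mathcal L-Q')G_0\rangle=\hbar\tau z^{-1}+O(z^{-2}),\qquad\langle(\Xi_\xi-\xi)G_0\rangle=\hbar\tau_x+O(z^{-1})\quad(j=k).$$
The coefficients in question consist of monomials of degree $k$. The matrix element of such a monomial with three or more factors is divisible by $\hbar^2$, hence zero. That of an ordered monomial is zero. So only products of two linear terms contribute.

The relevant linear terms of $\mathcal L$ and $G_0$ are
$$-z^{k-m-1}e_{-\alpha}\otimes E_{\alpha,k-m}\qquad\text{and}\qquad z^{m-k}\alpha(u)^{-1}e_\alpha\otimes E_{-\alpha,m},\qquad1\le m<k.$$
Those of $\Xi_\xi$ are those of $\mathcal L$ multiplied by $z\alpha(x)/\alpha(u)$. Since $E_{\alpha,k-m}E_{-\alpha,m}\mathbf 1=-\hbar\alpha(u)\mathbf 1$, we obtain
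$$\tau=(k-1)\sum_{\alpha>0}e_{-\alpha}e_\alpha,\qquad\tau_x=(k-1)\sum_{\alpha>0}\frac{\alpha(x)}{\alpha(u)}e_{-\alpha}e_\alpha.$$

For general $N$, let $\Omega'$ be $\Omega-\Omega_0$ acting on $V\otimes(V_1\otimes\dots\otimes V_N)$, and take
$$G=G_0\big(1-\hbar z^{-k}\mathrm{ad}_{u\otimes1}^{-1}\Omega'\big).$$
The second factor removes $\hbar\Omega'/z$ from $\nabla_z$. It also cancels the cross terms in the last sum of (3.5). The part of that sum acting on $V$ alone, added to $\hbar\tau_x$, gives
$$\hbar k\sum_{\alpha>0}\frac{\alpha(x)}{\alpha(u)}e_{-\alpha}e_\alpha=\hbar\sum_{\alpha>0}\frac{\partial_\xi\alpha(u)}{\alpha(u)}e_{-\alpha}e_\alpha.$$
The two adjustments in Definition 3.4 replace $e_{-\alpha}e_\alpha$ by $C_\alpha/2$, here and in $\tau$. The assertion for $t=z_a$ is immediate from (3.2). ∎

### 3.5 Canonical solutions and quantum Stokes matrices

Call $u$ *generic* if it separates the weights of $V$. For generic $u$, Proposition 3.6 gives a formal solution $G\hat H\mathcal E$ of $\nabla_zF=0$. Here $\hat H=1+O(z^{-1})$, and the part of $\hat H$ which changes the weight in $V$ is $O(z^{-k-1})$. A direction $\theta$ is *singular* for a difference $\beta\ne0$ of weights of $V$ if $\beta(u)e^{\mathrm ik\theta}<0$.

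We use the following classical facts [Bal, Sib].

- For a nonsingular $\theta$, a unique solution $F_\theta$ is asymptotic to the formal solution on a sector centred at $\theta$ of opening greater than $\pi/k$.
- This solution is holomorphic in the parameters, including $\hbar$, and the asymptotics are locally uniform.
- For $\theta<\theta'$, the matrix $F_{\theta'}^{-1}F_\theta$ is a product of unipotent factors, one for each singular direction between them. Apart from the identity, the components of a factor change the weight in $V$ by the differences $\beta$ singular in that direction.

For $Q=uz^k/k$ with $u$ real, put $\theta_l=(l-\frac12)\pi/k$ and $F_l=F_{\theta_l}$. The *quantum Stokes matrices* are defined by
$$F_l=F_{l+1}S_l,\qquad l\in\mathbb Z.$$
The components of $S_l-1$ change the weight in $V$ by elements $\beta$ with $\epsilon_l\beta(u)<0$. Uniqueness gives
$$F_{l+2k}(ze^{2\pi\mathrm i})=F_l(z)q^{2\Lambda},\qquad S_{l+2k}=q^{-2\Lambda}S_lq^{2\Lambda}.\tag{3.6}$$

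**Theorem 3.7.** *As long as $u$ is generic and $\theta$ is nonsingular, $\nabla_t\circ F_\theta=F_\theta\circ(\nabla^V_t+\nabla_t^{\mathcal M})$. Thus the ratios of canonical solutions are flat for $\nabla^V+\nabla^{\mathcal M}$. The matrices $S_l$ extend to flat sections over each real chamber.*

*Proof.* The operator $Z=F_\theta^{-1}\circ\nabla_t\circ F_\theta-\nabla^V_t-\nabla^{\mathcal M}_t$ is independent of $z$, by flatness. By Proposition 3.6 and the form of $\hat H$, we have $\mathcal EZ\mathcal E^{-1}=O(z^{-1})$ in the sector. Each exponential $e^{\beta(Q)}$ grows along some ray of the sector, so $Z=0$.

Suppose that $\hbar$ is imaginary and $u$ is real. Then $\mathcal E^{\pm1}$ is bounded on the ray $\arg z=\theta_l$, and the remainder in Proposition 3.6 is integrable. The Volterra equation on this ray shows that $F_l$ is the unique solution with $F_l\mathcal E^{-1}\to1$. It also shows that $F_l$ extends continuously to non-generic regular $u$. So $S_l$ is continuous on a chamber and flat off finitely many hyperplanes, hence flat. The resulting identities between its values at generic points are holomorphic in $\hbar$, so they hold for all $\hbar$. ∎

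## 4 Quantum Stokes matrices and bosonic extensions

From now on $Q=uz^k/k$, and positivity refers to $\mathcal C$. In this section $u\in\mathcal C$. A superscript $o$ marks objects attached to the equation
$$\frac{dF}{dw}=\Big(u\otimes1+\frac{\hbar\Omega}w\Big)F\tag{4.1}$$
on a product $U\otimes V$ of irreducible modules. This is the case $k=N=1$, $z_1=0$, with auxiliary module $U$.

### 4.1 Two points at infinity

Add irreducible modules $U$ and $V$ at points $z$ and $\zeta$. Superscripts $(1)$ and $(2)$ refer to $U\otimes\mathcal M$ and $V\otimes\mathcal M$. In this subsection, $\Omega$ and $\Omega_0$ act on $U\otimes V$.

Let $F_l(z|\zeta)$ be the canonical solution in $z$ when $V$ is regarded as part of $\mathcal M$, and define $F_m(\zeta|z)$ symmetrically. By Theorem 3.7,
$$Y_{l,m}=F_l(z|\zeta)F_m^{(2)}(\zeta)\quad(|z|>|\zeta|),\qquad Y'_{l,m}=F_m(\zeta|z)F_l^{(1)}(z)\quad(|\zeta|>|z|)$$
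solve the KZ equations in both variables. We work with $\log z$ and $\log\zeta$, for $|z|$ and $|\zeta|$ large. Continue $Y'_{l,m}$ across $|z|=|\zeta|$ with $0<\pm(\arg\zeta-\arg z)<2\pi$, and write the result as $Y_{l,m}R^\pm_{l,m}$.

**Lemma 4.1.** *For $0<\pm(m-l)<2k$ we have $R^\pm_{l,m}=q^{\pm\Omega_0}$. Moreover,*
$$R^+_{l,l}=S^o_{l-1}q^{\Omega_0},\qquad R^-_{l,l}=(S_l^o)^{-1}q^{-\Omega_0}.$$

*Proof.* By holomorphy we may take $\hbar$ imaginary. Let $z$ and $\zeta$ lie on the rays $\theta_l$ and $\theta_m$, and put $\varrho=|z^{k-1}(z-\zeta)|$. Apply to the equation in $z$ the gauge transformation $G^{(1)}$, followed by
$$1-\frac{\hbar\,\mathrm{ad}_{u\otimes1}^{-1}(\Omega-\Omega_0)}{z^{k-1}(z-\zeta)}.$$
For $|z|$ and $\varrho$ large, its coefficient becomes
$$Q'(z)+\frac{\hbar\Lambda^{(1)}}z+\frac{\hbar\Omega_0}{z-\zeta}+O\Big(\big(|z|^{-1}+\varrho^{-1}\big)\big(|z|^{-1}+|z-\zeta|^{-1}\big)\Big).$$
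The equation without the remainder has the solution $\mathcal E^{(1)}(z)(z-\zeta)^{\hbar\Omega_0}$. This solution and its inverse are bounded along the ray. The Volterra equation therefore gives
$$Y_{l,m}=(1+\mathrm{err})\,\mathcal E^{(1)}(z)\,\mathcal E^{(2)}(\zeta)\,(z-\zeta)^{\hbar\Omega_0}.\tag{4.2}$$
The error is bounded by a constant times the sum of $|z|^{-1}+|\zeta|^{-1}+\varrho^{-1}$ and the integral of the remainder from $z$ to infinity. The same estimate holds for $Y'_{l,m}$, with $z$ and $\zeta$ interchanged.

If the rays are distinct, then $|z-\zeta|$ is at least a fixed multiple of $\max(|z|,|\zeta|)$. So both errors tend to zero as $z,\zeta\to\infty$. The branches satisfy $\arg(\zeta-z)=\arg(z-\zeta)\pm\pi$, which proves the first claim.

Now let $m=l$. Put $w=(z^k-\zeta^k)/k$, and let $\zeta\to\infty$ with $w$ fixed. The equation in $z$, written in the variable $w$, converges to (4.1) locally uniformly for $w\ne0$. On the ray $\arg w=(l-\frac12)\pi$, the error in (4.2) is $O(|w|^{-1}+|\zeta|^{-1}\log|\zeta|)$. Put
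$$J(\zeta)=\mathcal E^{(1)}(\zeta)\,\mathcal E^{(2)}(\zeta)\,\zeta^{-(k-1)\hbar\Omega_0}.$$
Since $z-\zeta\sim w\zeta^{1-k}$, letting first $\zeta$ and then $|w|$ tend to infinity shows that $Y_{l,l}J^{-1}\to F^o_l(w)$.

Crossing with the sign $\pm$ changes $\arg w$ by $\mp\pi$. The same argument then gives $Y'_{l,l}J^{-1}\to F^o_{l\mp1}(w)q^{\pm\Omega_0}$. Thus
$$JR^\pm_{l,l}J^{-1}\to(F^o_l)^{-1}F^o_{l\mp1}q^{\pm\Omega_0}.$$
On $U[\mu]\otimes V[\mu']\otimes\mathcal M[\nu]$ we have
$$\Lambda^{(1)}+\Lambda^{(2)}-(k-1)\Omega_0=(\mu+\mu',\nu)+\tfrac{k-1}2\big(c_U+c_V-(\mu+\mu',\mu+\mu')\big).$$
So $J$ depends only on $\mu+\mu'$ and $\nu$, and commutes with the limit. Since $J^{\pm1}$ is bounded, $R^\pm_{l,l}$ equals that limit. ∎

**Remark 4.2.** Exchange relations were obtained from equations in two variables in [TLX] for $k=1$, and in [X2] for the model studied there.

### 4.2 Quantum Stokes multipliers

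If a vector $v$ spans a weight space, then $C_\alpha v=C_\alpha(v)v$ for a scalar $C_\alpha(v)$. The section
$$\mathbf v=\prod_{\alpha>0}|\alpha(u)|^{\hbar C_\alpha(v)/2}\,v\tag{4.3}$$
is flat for the Casimir connection on each real chamber. For an extremal vector of weight $\mu$, we have $C_\alpha(v)=|(\alpha,\mu)|$.

Let $v_i^+$ be a highest weight vector of $V_{\omega_i}$, and put $v_i^-=f_iv_i^+$. For $u\in\mathcal C$, these span the two highest weight spaces. Define the *Stokes multipliers* as the matrix elements
$$s_{i,l}=\langle\mathbf v_i^-|S_l|\mathbf v_i^+\rangle\quad(l\text{ even}),\qquad s_{i,l}=\langle\mathbf v_i^+|S_l|\mathbf v_i^-\rangle\quad(l\text{ odd}).$$
By Theorem 3.7, $s_{i,l}$ is a flat endomorphism of $\mathcal M$ of weight $\epsilon_l\alpha_i$. In the same way, (4.1) defines flat endomorphisms $s^o_{i,l}$ of $V$. On any module, let $K_i=q^{(\alpha_i,\mathrm{wt})}$.

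**Proposition 4.3.** *On $V\otimes\mathcal M$ we have*
$$\big(s^o_{i,l}\otimes1+K_i^{-\epsilon_l}\otimes s_{i,l}\big)S_l=S_l\big(s^o_{i,l}\otimes1+K_i^{\epsilon_l}\otimes s_{i,l}\big),\tag{4.4}$$
$$\big(\delta_{k1}\,s^o_{i,l}\otimes K_i^{-2\epsilon_l}+K_i^{-\epsilon_l}\otimes s_{i,l}\big)S_{l+1}=S_{l+1}\big(s^o_{i,l}\otimes1+K_i^{-\epsilon_l}\otimes s_{i,l}\big).\tag{4.5}$$
*For $l+2\le m\le l+2k-2$, the matrix $S_m$ commutes with $K_i^{-\epsilon_l}\otimes s_{i,l}$.*

*Proof.* Put $\Sigma_{l,m}=Y_{l+1,m}^{-1}Y_{l,m}$. This is the Stokes matrix of $F_l(z|\zeta)$, which is single-valued in $\zeta$, conjugated by $F_m^{(2)}(\zeta)$. Hence
$$\Sigma_{l,m+1}S_m^{(2)}=S_m^{(2)}\Sigma_{l,m},\qquad\Sigma_{l,m+2k}=q^{-2\Lambda^{(2)}}\Sigma_{l,m}q^{2\Lambda^{(2)}}.\tag{4.6}$$
Since $Y'_{l,m}=Y'_{l+1,m}S_l^{(1)}$, we also have $\Sigma_{l,m}=R^\pm_{l+1,m}S_l^{(1)}(R^\pm_{l,m})^{-1}$ for either sign. By Lemma 4.1,
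$$\Sigma_{l,l}=q^{-\Omega_0}S_l^{(1)}q^{\Omega_0}S^o_l,\qquad\Sigma_{l,l+1}=S_l^oq^{\Omega_0}S_l^{(1)}q^{-\Omega_0},$$
and $\Sigma_{l,m}=q^{\Omega_0}S_l^{(1)}q^{-\Omega_0}$ for $l+2\le m<l+2k$.

Take $U=V_{\omega_i}$, and take the matrix element which defines the multiplier. It is adjacent to the diagonal, so it is additive on these products of unitriangular matrices. The three expressions give, respectively,
$$s^o_{i,l}\otimes1+K_i^{\epsilon_l}\otimes s_{i,l},\qquad s^o_{i,l}\otimes1+K_i^{-\epsilon_l}\otimes s_{i,l},\qquad K_i^{-\epsilon_l}\otimes s_{i,l}.$$
For $k=1$, the second formula in (4.6) gives $s^o_{i,l}\otimes K_i^{-2\epsilon_l}+K_i^{-\epsilon_l}\otimes s_{i,l}$ for $\Sigma_{l,l+2}$. The first formula in (4.6) now gives all the claims. ∎

We need two facts about (4.1). First, variation of constants expresses the term linear in $\hbar$ of $S_l^o$ as the integral of $e^{-w\,\mathrm{ad}_{u\otimes1}}(\Omega-\Omega_0)\,dw/w$ between the two rays. Taking residues gives
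$$s^o_{i,l}=2\pi\mathrm i\hbar d_i\,e_i+O(\hbar^2)\quad(l\text{ even}),\qquad s^o_{i,l}=2\pi\mathrm i\hbar d_i\,f_i+O(\hbar^2)\quad(l\text{ odd}).\tag{4.7}$$

Second, take $U=V=V_{\omega_i}$. On the span of $v_i^+\otimes v_i^-$ and $v_i^-\otimes v_i^+$, the residue $\hbar\Omega$ is a scalar plus $\hbar d_i\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The symmetry which sends $w$ to $-w$ and swaps the two vectors shows that all Stokes multipliers of this system equal one number $\gamma$. The trace of the monodromy gives $2+\gamma^2=q_i^2+q_i^{-2}$. By (4.7), therefore,
$$s^o_{i,l}\,\mathbf v_i^{\mp}=(q_i-q_i^{-1})\,\mathbf v_i^{\pm}\qquad\text{for }\epsilon_l=\pm1.\tag{4.8}$$

**Theorem 4.4.** *The operators $K_i$ and $B_{i,l}=\epsilon_ls_{i,l}$ define a representation of $\mathcal A_k$ on $\mathcal M$ by flat endomorphisms over $\mathcal C$.*

*Proof.* The first relation in (2.2) records the weight of $s_{i,l}$. The second follows from (3.6). Indeed, along the matrix element $s_{i,l}$, the operator $\Lambda$ changes by $-d_i-\epsilon_l(\alpha_i,\nu)$, where $\nu$ is the initial weight in $\mathcal M$.

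For (2.4), take $V=V_{\omega_j}$ in the last two assertions of Proposition 4.3, and take the matrix element defining $s_{j,m}$. The terms with $K_i^{-\epsilon_l}\otimes s_{i,l}$ give the $q$-commutator. The terms with $s^o_{i,l}$ vanish for $i\ne j$, for weight reasons. For $i=j$ and $m=l+1$, formula (4.8) gives
$$q_i^{-1}s_{i,l}s_{i,l+1}-q_is_{i,l+1}s_{i,l}=(q_i-q_i^{-1})\big(1-\delta_{k1}K_i^{-2\epsilon_l}\big).\tag{4.9}$$
This proves (2.4).

For (2.3), let $i\ne j$, $n=-a_{ij}$ and $V=V_{\omega_j}$. The vectors $w_p=f_i^pv_j^-/p!$, $0\le p\le n$, span weight spaces. We have $K_iw_p=q_i^{n-2p}w_p$ and $K_iv_j^+=v_j^+$. Define $t_p$ and $x_p$ by
$$s^o_{i,l}\mathbf w_{p+1}=t_p\mathbf w_p,\qquad x_p=\langle\mathbf w_p|S_l|\mathbf v_j^+\rangle\qquad(l\text{ even}),$$
$$s^o_{i,l}\mathbf w_p=t_p\mathbf w_{p+1},\qquad x_p=-\langle\mathbf v_j^+|S_l^{-1}|\mathbf w_p\rangle\qquad(l\text{ odd}),$$
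with $t_n=0$ and $x_{n+1}=0$. In both cases $x_0=s_{j,l}$. Take matrix elements of (4.4), after multiplying it on both sides by $S_l^{-1}$ if $l$ is odd. We get
$$t_px_{p+1}=\big(x_ps_{i,l}-q_i^{2p-n}s_{i,l}x_p\big)\cdot\begin{cases}1&l\text{ even},\\-q_i^{n-2p}&l\text{ odd}.\end{cases}\tag{4.10}$$
Iterating for $p=0,\dots,n$ and using the $q$-binomial theorem gives (2.3). ∎

## 5 Monodromy

In this section $\hbar\notin\mathbb Q$, and the points $z_a$ are fixed until Theorem 5.4(3). We identify $\mathcal M$ and $V$ with their spaces of flat sections over $\mathcal C$.

### 5.1 Crossing a wall

Let $r_i$ be a simple reflection, with Tits lift $\tilde r_i=\exp(-e_i)\exp(f_i)\exp(-e_i)$. Let $P_i$ be continuation from $\mathcal C$ to $r_i\mathcal C$ along the path
$$u(\phi)=u^0+\delta e^{\mathrm i\phi}\alpha_i,\qquad0\le\phi\le\pi.$$
Here $u^0$ is an interior point of the wall $\alpha_i=0$ of $\mathcal C$, and $\delta>0$ is small. The equivariant monodromy representation of $Br_W$ sends the $i$-th generator to
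$$\sigma_i=P_i^{-1}\tilde r_i.$$
For an extremal vector $v\in V$ of weight $\mu$, with $v'=\tilde r_iv$, formula (4.3) gives
$$\sigma_i\mathbf v=q^{-|(\alpha_i,\mu)|/2}\,\mathbf v'.\tag{5.1}$$

Choose $u^0$ so that a difference of weights of $V$ vanishes on it only if it lies in $\mathbb Z\alpha_i$. The next argument follows the classical one of [Bo1].

**Lemma 5.1.** *There are factorizations $S_l=S_l'S_l''$ with the following properties. The components of $S_l''-1$ change the weight in $V$ by positive multiples of $-\epsilon_l\alpha_i$. Those of $S_l'-1$ change it by elements $\beta$ with $\epsilon_l\beta(u^0)<0$. Moreover,*
$$(\sigma_i\otimes\sigma_i)\,S_l\,(\sigma_i\otimes\sigma_i)^{-1}=S''_{l+1}S_l'.\tag{5.2}$$

*Proof.* Along the path, the singular directions of multiples of $\alpha_i$ are $(\pi l-\phi)/k$. All other singular directions are within $O(\delta\sin\phi)$ of the directions $\pi l/k$. So for small $\delta$, the directions
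$$\frac{\pi l-(\pi+\phi)/2}k\quad(0\le\phi<\pi),\qquad\frac{\pi l-\phi/2}k\quad(0<\phi\le\pi)$$
are nonsingular. Let $F_l$ and $\tilde F_l$ be the corresponding canonical solutions. Define $F_l=\tilde F_lS_l''$ and $\tilde F_l=F_{l+1}S_l'$. These matrices have the stated components, and they are flat by Theorem 3.7.

At $\phi=0$ the first family of directions is $\theta_l$, so $S_l=S_l'S_l''$. At $\phi=\pi$ the second family is $\theta_l$, so the Stokes matrix over $r_i\mathcal C$ is $S''_{l+1}S_l'$. By equivariance, that Stokes matrix is also the conjugate of $S_l$ by $\tilde r_i\otimes\tilde r_i$. ∎

**Theorem 5.2.** *For every word $a$ in the generators of $\mathcal A_k$, we have $\sigma_i\,a\,\sigma_i^{-1}=T_i(a)$ on $\mathcal M$.*

*Proof.* For $a=K_j$ this holds because $\sigma_i$ acts on weights by $r_i$.

Take $V=V_{\omega_i}$. By (5.1), $\sigma_i\mathbf v_i^\pm=\pm q_i^{-1/2}\mathbf v_i^\mp$. The diagonal block of $S_l'$ on these two vectors is the identity. Hence (5.2) gives
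$$\sigma_is_{i,l}\sigma_i^{-1}=-s_{i,l+1},\tag{5.3}$$
which is the claim for $B_{i,l}$.

Take $V=V_{\omega_j}$ with $j\ne i$, and use the notation of (4.10). By (5.1),
$$\sigma_i\mathbf v_j^+=\mathbf v_j^+,\qquad\sigma_i\mathbf w_0=q_i^{-n/2}\mathbf w_n,\qquad\sigma_i\mathbf w_n=(-1)^nq_i^{-n/2}\mathbf w_0.$$
Order the weights by their values on $u^0$. The highest level is spanned by $v_j^+$, and the next by the $w_p$. Each $S''_m$ fixes $|\mathbf v_j^+\rangle$ and $\langle\mathbf v_j^+|$.

For even $l$, the factor $S''_{l+1}$ also fixes $\langle\mathbf w_n|$. Therefore
$$\langle\mathbf w_n|S''_{l+1}S_l'|\mathbf v_j^+\rangle=\langle\mathbf w_n|S_l|\mathbf v_j^+\rangle=x_n.$$
For odd $l$, we use that $S_l'$ is block unitriangular:
$$\langle\mathbf v_j^+|S''_{l+1}S_l'|\mathbf w_n\rangle=-\langle\mathbf v_j^+|(S_l')^{-1}|\mathbf w_n\rangle=-\langle\mathbf v_j^+|S_l^{-1}|\mathbf w_n\rangle=x_n.$$
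So (5.2) gives $\sigma_is_{j,l}\sigma_i^{-1}=q_i^{\epsilon_ln/2}x_n$. Put $\gamma_l=t_0\cdots t_{n-1}$. Iterating (4.10), and using $\sum_{p=0}^{n-1}(n-2p)=n$ for odd $l$, we obtain for both parities
$$\gamma_l\,\sigma_iB_{j,l}\sigma_i^{-1}=\sum_{p=0}^n(-1)^pq_i^{n/2-p}\binom np_iB_{i,l}^pB_{j,l}B_{i,l}^{n-p}.$$

It remains to compute $\gamma_l$. It is the matrix element of $(s^o_{i,l})^n$ between $\mathbf w_0$ and $\mathbf w_n$, and it is an entire function of $\hbar$. Formula (5.3) for $k=1$, with the action of $\sigma_i$ on $\mathbf w_0$ and $\mathbf w_n$, gives $\gamma_{l+1}=\gamma_l$.

Let $\kappa_p$ be the eigenvalue of $s^o_{i,0}s^o_{i,1}$ on $\mathbf w_p$, and put $\kappa_{-1}=0$. Formula (4.9) for $k=1$ reads
$$\kappa_p=q_i^2\kappa_{p-1}+(q_i^2-1)\big(1-q_i^{4p-2n}\big).$$
Its solution is $\kappa_p=(q_i^{2p+2}-1)(1-q_i^{2p-2n})$. Hence
$$\gamma_0\gamma_1=\kappa_0\cdots\kappa_{n-1}=\prod_{p=1}^n(q_i^p-q_i^{-p})^2.$$
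By (4.7), $\gamma_l\sim n!\,(2\pi\mathrm i\hbar d_i)^n$ as $\hbar\to0$. So $\gamma_l=\prod_{p=1}^n(q_i^p-q_i^{-p})$, and we obtain (2.5). ∎

### 5.2 Irreducibility

Let $N=1$, $z_1=0$ and $V_1=V_\lambda$. We write $\mathcal M_\lambda^{\mathfrak b}=V_\lambda\otimes\mathcal F$ and $\mathcal M_\lambda=\bigoplus_{\mathfrak b}\mathcal M_\lambda^{\mathfrak b}$.

**Proposition 5.3.** *Each $\mathcal M^{\mathfrak b}_\lambda$ is an irreducible $\mathcal A_k$-module.*

*Proof.* Take $V=\mathfrak g$ and a generic $u\in\mathcal C$. Let $\mathcal M'$ be a nonzero submodule of the fibre at $u$. It is graded by weights, because $q$ is not a root of unity.

We first show that $S_l$ preserves $V\otimes\mathcal M'$. Let $Y$ be the block of $S_l$ from $V\otimes\mathcal M'$ to $V\otimes(\mathcal M^{\mathfrak b}_\lambda/\mathcal M')$. It satisfies (4.4). Suppose that $Y\ne0$, and decompose it by the change of weight in $V$. Choose a nonzero component $Y_\beta$ with $\epsilon_l\beta(u)$ maximal; this number is negative. The component of (4.4) of weight $\beta+\epsilon_l\alpha_i$ says that $Y_\beta$ commutes with $s^o_{i,l}\otimes1$.

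By (4.9), the operators $s^o_{i,l}$, $K_i^{\epsilon_l}s^o_{i,l+1}$ and $K_i^{\epsilon_l}$ define, after rescaling, an action of $U_{q_i}(\mathfrak{sl}_2)$ on $V$. The first of them is the raising operator. An element of $\mathrm{End}\,V$ of pure weight which commutes with it is a highest weight vector of a finite dimensional module. So $\epsilon_l(\alpha_i,\beta)\ge0$ for all $i$. This contradicts $\epsilon_l\beta(u)<0$.

Now fix a space of given total weight. Let $A$ be its intersection with $V\otimes\mathcal M'$, and let $\omega$ be the exterior product of a basis of $A$. Since the $S_l$ are unipotent on $A$, the function
$$\omega(z)=F_l(z)\,\omega\big/\det(\mathcal E(z)|_A)$$
is independent of $l$. It is single-valued by (3.6), and it tends to $\omega$ as $z\to\infty$.

At $z=0$ the residue $\hbar\Omega$ is semisimple with eigenvalues in $\hbar\mathbb Q$, so it is nonresonant. Thus $\omega(z)$ is a finite sum of holomorphic functions multiplied by powers $z^{\hbar t}$ with $t\in\mathbb Q$. Single-valuedness leaves only $t=0$. By Liouville's theorem $\omega(z)$ is constant, so $F_l(z)A=A$.

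It follows that $V\otimes\mathcal M'$ is preserved by $\mathcal L(z)+\hbar\Omega/z$ for all $z$. Hence $\mathcal M'$ is preserved by $\mathfrak g$ acting on $V_\lambda$ and by $\mathfrak g_+$ acting on the fibre $\mathcal F_Q$. It remains to see that $\mathcal F_Q$ is irreducible. Any nonzero submodule contains a nonzero vector killed by $z^{-1}\mathfrak n[[z^{-1}]]$, since this algebra raises weights. The symbol of that vector is an invariant function on the space of polynomials $uz^{k-1}+\sum_{m\le k-2}\mathfrak nz^m$. The group $\exp(z^{-1}\mathfrak n[[z^{-1}]])$ acts transitively on this space, by conjugation followed by truncation. So the vector is a multiple of $\mathbf 1$, which generates $\mathcal F_Q$. ∎

### 5.3 The Drinfeld–Kohno theorem at a pole of order $k+1$

Let $m\in\mathcal M_\lambda^{\mathfrak b}$ be the tensor product of a $\mathfrak b$-highest vector of $V_\lambda$ with $\mathbf 1$, and let $\nu$ be its weight. By (3.3), $m$ is flat for the connection of Theorem 3.3. So
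$$\mathbf m=\prod_\alpha|\alpha(u)|^{\hbar(\alpha,\nu)/2}\,m,$$
with the product over the roots of $\mathfrak b$, is flat for $\nabla^{\mathcal M}$ on real chambers. Let $\mathbf m'$ be the section attached in the same way to $\tilde r_im$.

**Theorem 5.4.** *Let $\mathfrak g$ be a simple Lie algebra, $k\ge1$ and $\hbar\notin\mathbb Q$.*

1. *For the standard Borel subalgebra $\mathfrak b$, the quantum Stokes multipliers identify $\mathcal M^{\mathfrak b}_\lambda$ with $L_k(\lambda-(k-1)\rho)$. The other summands of $\mathcal M_\lambda$ are its pullbacks along products of the $T_i$.*

2. *Every element of a summand $\mathcal M_\lambda^{\mathfrak b}$ has the form $a\,\mathbf m$ with $a\in\mathcal A_k$. The monodromy of the isomonodromy KZ connection is*
$$\sigma_i(a\,\mathbf m)=q^{\mp(\alpha_i,\nu)/2}\,T_i(a)\,\mathbf m',$$
*with the upper sign if $\alpha_i$ is a root of $\mathfrak b$, and the lower sign otherwise.*

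3. *For arbitrary $V_1,\dots,V_N$, the monodromy representation of $P_N\times Br_W$, where $P_N$ is the pure braid group of the points $z_a$, is*
$$\bigoplus_\lambda\mathrm{Hom}_{\mathfrak g}(V_\lambda,V_1\otimes\dots\otimes V_N)\otimes\mathcal M_\lambda.$$
*Here $P_N$ acts on the first factor by the monodromy of the ordinary KZ connection, and $Br_W$ acts on the second factor by (2).*

*Proof.* For the standard $\mathfrak b$, the section $\mathbf m$ has weight $\lambda-(k-1)\rho$, and all other weights are lower. So it is killed by the $B_{i,l}$ with $l$ even. Proposition 5.3 gives the first assertion of (1). The second follows from Theorem 5.2, since $\sigma_i$ maps $\mathcal M_\lambda^{\mathfrak b}$ onto $\mathcal M_\lambda^{r_i\mathfrak b}$.

The formula for $\mathbf m$ gives $\sigma_i\mathbf m=q^{\mp(\alpha_i,\nu)/2}\mathbf m'$. So (2) follows from Theorem 5.2 and Proposition 5.3.

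For (3), substitute $z_a=tz_a^0$. By (3.2) and (3.5), the connection has a logarithmic pole along $t=0$, with constant residue $\hbar\sum_{a<a'}\Omega^{(aa')}$. This residue is semisimple with eigenvalues in $\hbar\mathbb Q$, hence nonresonant. So a unique holomorphic gauge transformation $1+O(t)$ replaces the logarithmic coefficients of the connection by their values at $t=0$. By uniqueness it is globally defined and equivariant. The resulting connection is the sum of two commuting parts. One is the ordinary KZ connection in the points $z_a$. The other is the connection over $\mathbb B$ for the single module $V_1\otimes\dots\otimes V_N$ placed at $0$. Decomposing that module into irreducibles proves (3). ∎
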